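\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
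\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[The order type of the set of growth rates]{On the order type of the set of growth rates of a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fujiwara and Sela proved that the growth rates of a non-elementary hyperbolic group, taken over all finite generating sets, form a well-ordered set. They conjectured that its order type is $\omega^\omega$, and confirmed this for limit groups over free groups. In this paper, we prove the conjecture for every virtually torsion-free hyperbolic group. The main step is to show that the closure of the set of $n$-marked subgroups of a torsion-free hyperbolic group has Cantor--Bendixson rank at most $4n^2$. Neither linearity nor residual finiteness is assumed.
\end{abstract}

\maketitle

\section{Introduction}
An \textit{$n$-marked group} is a group $G$ together with a generating $n$-tuple $S$. It is determined by a normal subgroup of the free group $F_n$, and pointwise convergence of these subgroups makes the set $\cG_n$ of $n$-marked groups a compact metrizable space. The \textit{growth rate} of $(G,S)$ is
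\[
e(G,S)=\lim_{m\to\infty}\#\{g\in G\mid |g|_S\le m\}^{1/m}.
\]
Degenerations in $\cG_n$ are a basic source of accumulation points of growth rates. This was seen for hyperbolic Coxeter polygons by Floyd \cite{Floyd} and for polyhedra by Kolpakov \cite{Kolpakov}. Yukita explained both results by proving that $e$ is continuous on the space of Coxeter systems \cite{Yukita}, and later treated Dyer systems \cite{YukitaDyer}.

One may also fix the group and vary the generators. For a non-elementary hyperbolic group $\Gamma$, put
\[
\xi(\Gamma)=\{e(\Gamma,S)\mid S\text{ is a finite generating set of }\Gamma\}.
\]
Fujiwara and Sela proved a continuity theorem in this setting and deduced that $\xi(\Gamma)$ is well-ordered \cite{FS}; see \cite{FKT} for recent work on its smallest elements. They conjectured that the order type is always $\omega^\omega$, as it is for the volumes of hyperbolic $3$-manifolds (see \cite[Section 4 and Problem 7.4]{FS}). We prove the following (see Section \ref{sec:growth}).

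\begin{theoA}
If $\Gamma$ is a non-elementary, virtually torsion-free hyperbolic group, then $\xi(\Gamma)$ has order type $\omega^\omega$.
\end{theoA}

The difficulty is the upper bound: one has to limit how many times in succession a generating $n$-tuple can degenerate. Let $\cL_n(\Gamma)\subset\cG_n$ be the closure of the set of $n$-marked subgroups of $\Gamma$. Its points are called \textit{$\Gamma$-limit groups}. We write $X^{(m)}$ for the $m$-th derived set of a space $X$.

\begin{theoB}
If $\Gamma$ is a non-elementary torsion-free hyperbolic group, then $\cL_n(\Gamma)^{(4n^2)}=\emptyset$ for every $n\geq1$.
\end{theoB}

Fujiwara and Sela obtained the order type $\omega^\omega$ for limit groups over free groups \cite[Theorem 4.2]{FS}, using Louder's theorem on Krull dimension \cite{Louder}. For free $\Gamma$, the finiteness of the Cantor--Bendixson rank of $\cL_n(\Gamma)$ is due to Louder and to Ould Houcine \cite{OH}. These results rest on the dimension of representation varieties, and the argument for the Cantor--Bendixson rank adapts to linear groups. However, torsion-free hyperbolic groups need not be linear \cite{CST}.

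Our substitute for that dimension has two parts. The first is an accessibility theorem for iterated splittings over abelian subgroups (see Section \ref{sec:access} for the definitions).

\begin{theoC}
Let $G$ be an $n$-generated torsion-free CSA group whose abelian subgroups are finitely generated. If a hierarchy of $G$ contains $b$ free products and has $k$ non-abelian leaves, then $2b+k\le 2n-2$.
\end{theoC}

For a single graph of groups, bounds of this kind are the acylindrical accessibility theorems of Sela \cite{SelaAcc} and Weidmann \cite{Weidmann}. The point of Theorem C is that the bound does not depend on the depth of the hierarchy. Unlike the hierarchical theorems of \cite{DP,LT}, it involves no presentation. The proof uses foldings \cite{BF} and an index modelled on that of Gaboriau and Levitt \cite{GaL}.

The second part identifies $b+1$ with the dimension of a space of cocycles into an algebra of affiliated operators, a tool taken from Peterson and Thom \cite{PT}. We show that a nearby limit group has either a smaller value of $b$ or is a Dehn filling, and that these fillings are governed by at most $4n-2$ integer parameters.

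We do not bound the Krull dimension of $\Gamma$-limit groups. The conjecture of Fujiwara and Sela also remains open for hyperbolic groups that are not virtually torsion-free.

\section{The marked subgroups and the ultrapowers}\label{sec:pre}
Until the end of Section \ref{sec:space}, $\Gamma$ is a non-elementary torsion-free hyperbolic group with a fixed word length $|\cdot|$. We put $\|g\|=\lim|g^m|/m$.

Let $I$ be the set of nontrivial homomorphisms $F_n=\gen{x_1,\dots,x_n}\to\Gamma$, and let $\beta I$ be the compact space of ultrafilters on $I$. The sets $\{q\mid U\in q\}$, for $U\subset I$, form a basis of its topology. For $p\in\beta I$, let $\Gamma_p\supset\Gamma$ and ${}^*\Z\supset\Z$ be the ultrapowers. Lengths and powers are computed coordinatewise, and $\mu\ll\nu$ means that $m\mu<\nu$ for every positive integer $m$. Let $L_p\le\Gamma_p$ be the marked group generated by the elements $(h(x_i))_{h\in I}$. The map $p\mapsto L_p$ is continuous. Its image is $\cL_n(\Gamma)$ minus the trivial group, which is an isolated point.

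Every system of equations over $\Gamma$ in finitely many variables is equivalent to a finite subsystem \cite{SelaVII}. Hence, for a finitely generated $A\le\Gamma_p$, taking the $h$-th coordinates of a set of generators defines a homomorphism
\[
r_h:A\to\Gamma\qquad\text{for $p$-almost every }h.
\]

A group is \textit{CSA} if its maximal abelian subgroups are malnormal. The groups $\Gamma$, $\Gamma_p$ and their subgroups are torsion-free and CSA. Every $z\in\Gamma_p\setminus\{1\}$ can be written as $z=c^N$, where $N\in{}^*\Z$ and almost every coordinate of $c$ generates a maximal cyclic subgroup. The centralizer of $z$ is $\{c^M\mid M\in{}^*\Z\}$. We call $z$ \textit{long} if $N\notin\Z$.

We use three standard properties of $\Gamma$, in which $K$ is an integer depending only on $\Gamma$. For the first two, see \cite{CF}.
\begin{itemize}
\item[(H1)] For every $c\in\Gamma$, the power $c^K$ is conjugate to an element $u$ with $|u^m|=m|u|$ for all $m\ge1$.
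\item[(H2)] If the axes of $u,v\ne1$ fellow travel in the same direction along a segment whose length is a sufficiently large multiple of $\|u\|+\|v\|$, then $u$ and $v$ are positive powers of a common element. The multiple depends only on $\Gamma$ and the fellow-travelling constant.
\item[(H3)] If $c,d\neq1$ have length at most $\ell$ and $tdt^{-1}$ commutes with $c$, then $t=c^N\gamma$ with $|\gamma|\le K\ell$ and $|c^N|\le\|c^N\|+K\ell$.
\end{itemize}
Property (H3) holds because the axes of $c$ and $d$ pass within $O(\ell)$ of the identity, and $t$ carries the second to the first.

\begin{lem}\label{lem:long}
Let $z_1,\dots,z_r\in\Gamma_p$, with $r\geq 1$, be long elements whose centralizers are pairwise non-conjugate. If $|g|\ll\max_j\|z_j\|$, then $z_1\cdots z_rg$ has infinite order in the abelianization of $\Gamma_p$.
\end{lem}
\begin{proof}
Write $z_j=c_j^{N_j}$ with $N_j>0$ infinite, and assume that $\|z_1\|$ is maximal. Let $u_j$ be a conjugate of $c_j^K$ as in (H1). Choose $M\in{}^*\Z$ with
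\[
|g|+|u_1|+\dots+|u_r|\ll M|u_1|\ll N_1|u_1|,
\]
and let $\sigma$ be the $M$-th power of a geodesic word for $u_1$.

In each coordinate we use the counting function of Epstein and Fujiwara,
\[
f_\sigma(x)=|x|-\min_\alpha\bigl(|\alpha|-|\alpha|_\sigma\bigr).
\]
Here $\alpha$ runs over the words representing $x$, and $|\alpha|_\sigma$ is the largest number of disjoint copies of $\sigma$ in $\alpha$. Minimizing words are uniform quasi-geodesics, and $f_\sigma-f_{\sigma^{-1}}$ is a quasimorphism whose defect is bounded independently of $\sigma$ \cite{EF,CF}. It therefore induces a homomorphism $\varphi$ from $\Gamma_p$ to the torsion-free abelian group ${}^*\Z/\Z$.

If $f_{\sigma^{\pm1}}(x)\neq0$, then a minimizing word for $x$ contains $\sigma^{\pm1}$. This is impossible for $x=g$, which is too short. For $x=u_j^{N_j}$, it implies by (H2) that $u_j$ and a conjugate of $u_1^{\pm1}$ are positive powers of a common element. The hypothesis then forces $j=1$, and malnormality forces the sign $+$. Finally, $f_\sigma(u_1^{N_1})\ge\lfloor N_1/M\rfloor$ is infinite. Thus $\varphi(z_1\cdots z_rg)=\varphi(z_1)\ne0$.
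\end{proof}

\begin{cor}\label{cor:abelian}
\textup{(i)} Abelian subgroups of a finitely generated group $A\le\Gamma_p$ are finitely generated.

\textup{(ii)} Let $P_1,\dots,P_r\le\Gamma_p$ be nontrivial finitely generated abelian groups with pairwise non-conjugate centralizers. If each is generated by conjugates of elements of $\gen{\Gamma,g_1,\dots,g_m}$, then $\sum_j(\rank P_j-1)\le m$.
\end{cor}
\begin{proof}
In an abelian subgroup $P$, the elements that are not long form a cyclic subgroup. If $P\le A$, this subgroup contains the kernel of $P\to A^{\rm ab}$ by Lemma \ref{lem:long}, which gives (i).

For (ii), choose $P_j'\le P_j$ of rank $\rank P_j-1$ whose nontrivial elements are all long. By Lemma \ref{lem:long}, $\bigoplus P_j'$ injects into the quotient of $\Gamma_p^{\rm ab}$ by the image of $\Gamma$. Its image lies in an $m$-generated subgroup.
\end{proof}

Let a finitely generated group $G$ be hyperbolic relative to a finite family $\cP$; we allow $\cP=\{G\}$. The family $\cP$ is almost malnormal. If $G$ is torsion-free, then a nontrivial abelian subgroup is either conjugate into a member of $\cP$ or lies in a maximal cyclic subgroup which can be added to $\cP$ \cite{OsinEl}. A \textit{filling} of $(G,\cP)$ is an epimorphism from $G$ whose kernel is normally generated by its intersections with the members of $\cP$.

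\begin{theo}[Osin \cite{OsinFill}]\label{theo:fill}
For every finite set $B\subset G$ there is a finite set $\Omega\subset\bigcup_{P\in\cP}P\setminus\{1\}$ with the following property. A filling that kills no element of $\Omega$ is injective on $B$, and its target is hyperbolic relative to the images of the members of $\cP$.
\end{theo}

\section{The hierarchies of CSA groups}\label{sec:access}
In this section, all groups are torsion-free and CSA, and their abelian subgroups are finitely generated.

\begin{defi}
A \textit{hierarchy} $\cH$ of $G$ is a finite rooted tree of nontrivial finitely generated subgroups, with root $G$, of the following kind. Each node $A$ that is not a leaf has a splitting
\[
A=A_1*_CA_2\qquad\text{or}\qquad A=A_1*_C,
\]
and its children are the factors $A_i$. The group $C$ is abelian, and is nontrivial in the second case. Every non-cyclic abelian subgroup of $A$ is conjugate into a factor. We denote by $b(\cH)$ the number of splittings with $C=1$, and by $k(\cH)$ the number of non-abelian leaves.
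\end{defi}

All $G$-sets in this section have finitely many orbits and finitely generated stabilizers. Let $\Phi$ be a conjugation-invariant real function on the finitely generated subgroups of $G$. For a $G$-set $X$, let $\Phi(X)$ be the sum of $\Phi(G_x)$ over orbit representatives. For $x,x'\in X$, let $X/(x\sim x')$ be the quotient by the smallest invariant equivalence relation identifying them, and put
\[
\kappa(x,x')=\Phi\bigl(X/(x\sim x')\bigr)-\Phi(X).
\]
The stabilizer of the new point is $\gen{G_x,G_{x'}}$ if $x$ and $x'$ lie in different orbits, and is $\gen{G_x,t}$ if $x'=tx$.

Let $P$ be a maximal abelian subgroup. We call $z\in X$ a \textit{$P$-neighbour} of $y\in X$ if some $a\in P\setminus\{1\}$ satisfies $az=z$ or $ay=z$. Such an $a$ is a \textit{witness}.

\begin{defi}
The function $\Phi$ is a \textit{weight} on $G$ if $\Phi(1)=-1$, if $\Phi$ vanishes on nontrivial abelian subgroups, and if the following hold in every $G$-set.
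\begin{itemize}
\item[(W1)] $\kappa(x,x')\le1$.
\item[(W2)] $\kappa(x,x')\le0$ if $G_x\cap G_{x'}\ne1$.
\item[(W3)] $\kappa(y,z_1)\le\frac12$ if $z_1,z_2$ are $P$-neighbours of $y$ and $g\{y,z_1\}=\{y,z_2\}$ for some $g\notin P$.
\end{itemize}
\end{defi}

Condition (W3) is what allows the induction below to proceed without loss. Condition (W2) implies:
\begin{itemize}
\item[(W2$'$)] $\kappa(x,x')\le0$ if there are commuting nontrivial elements $c\in G_x$ and $c'\in G_{x'}$.
\end{itemize}
Indeed, adding the orbit $G/\gen{c,c'}$ does not change $\Phi(X)$. Identifying its base point first with $x$ and then with $x'$ yields $X/(x\sim x')$, and (W2) applies to both steps.

\begin{lem}\label{lem:base}
The function equal to $-1$ on the trivial subgroup, $0$ on the other abelian subgroups, and $\frac12$ on non-abelian subgroups is a weight.
\end{lem}
\begin{proof}
The description of the new stabilizer gives (W1), and gives $\kappa\le\frac12$ when both stabilizers are nontrivial. Condition (W2) is clear if one stabilizer is non-abelian. If both are abelian, then so is the new one, because $G$ is CSA.

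For (W3), it suffices to show that $G_y\ne1$, since then $G_{z_1}\neq1$ by the definition of a neighbour. If $G_y=1$, then $gy=z_2$. So $G_{z_2}=1$ and $z_2=ay$ with $a\in P$. This gives $g=a\in P$, a contradiction.
\end{proof}

Now let $G$ split as in the definition of a hierarchy, with Bass--Serre tree $\cT$, and suppose that weights are given on the factors. By conjugation, every vertex stabilizer $G_v$ carries a weight.

A \textit{configuration} consists of $G$-sets $V$ and $E$, with equivariant maps to the vertices and to the oriented edges of $\cT$, and an equivariant terminus map $E\to V$ covering that of $\cT$. We define $\Phi(V)$ using the weight of $G_v$ for the points over $v$. The \textit{index} of the configuration is
\[
\Phi(V)+\tfrac12\,\#\{\text{free orbits in }E\}.
\]
Let $\ep,\ep'\in E$ lie over the same oriented edge. Identifying them lowers the number of free orbits by $\delta(\ep,\ep')$. Here $\delta(\ep,\ep')=1$ if $\ep\ne\ep'$ and at least one of them has trivial stabilizer, and $\delta(\ep,\ep')=0$ otherwise. If $x,x'$ are their termini, then (W1) and (W2$'$) give
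\begin{equation}\label{eq:one}
\kappa(x,x')\le\delta(\ep,\ep').
\end{equation}

\begin{lem}\label{lem:two}
Let $x,x'\in V$ lie over $v$. For $i=1,2$, let $\ep_i,\ep_i'$ have termini $x,x'$ and lie over an oriented edge $\eta_i$, where $\eta_1\ne\eta_2$. Then the three identifications $x\sim x'$, $\ep_1\sim\ep_1'$ and $\ep_2\sim\ep_2'$ together do not increase the index.
\end{lem}
\begin{proof}
By \eqref{eq:one} we may assume that $\delta(\ep_1,\ep_1')=\delta(\ep_2,\ep_2')=1$. By (W1) we may assume that the two edge identifications together remove only one free orbit. We must show that $\kappa(x,x')\le\frac12$.

Suppose that one pair, say the first, lies in two different free orbits. Identifying it leaves every free edge free, so it must also identify $\ep_2$ with $\ep_2'$. Thus $\{\ep_2,\ep_2'\}=g\{\ep_1,\ep_1'\}$ for some $g\in G_v$, and $g\ne1$ because $\eta_1\ne\eta_2$. Then $g^2\neq1$ fixes $x$ and $x'$, and (W2) applies.

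Otherwise each pair meets exactly one free orbit. It is the same orbit for both, since only one is removed. So there are $\ep\in\{\ep_1,\ep_1'\}$ with trivial stabilizer and $g\in G_v$ such that
\[
\{\ep_1,\ep_1'\}=\{\ep,\zeta_1\},\qquad g\{\ep_2,\ep_2'\}=\{\ep,\zeta_2\}.
\]
Note that $g$ does not fix $\eta_1$. Let $y,z_1,z_2$ be the termini of $\ep,\zeta_1,\zeta_2$. Then $\{y,z_1\}=\{x,x'\}$ and $g\{y,z_1\}=\{y,z_2\}$. For each $i$, some $a_i\in G_{\eta_1}\setminus\{1\}$ fixes $\zeta_i$ or sends $\ep$ to $\zeta_i$. Hence $z_1,z_2$ are $P$-neighbours of $y$, where $P$ is the maximal abelian subgroup of $G_v$ containing $G_{\eta_1}$.

If $g\notin P$, then (W3) applies. Let $g\in P$. Since $gy=y$ or $gz_1=y$, one of the nontrivial elements $g,a_1,ga_1$ of $P$ fixes $y$. It follows that $G_{z_1}\cap P\ne1$ as well, and (W2$'$) applies.
\end{proof}

A finitely generated subgroup $A\le G$ acts cocompactly on some subtree of $\cT$, with finitely generated stabilizers. Put
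\begin{equation}\label{eq:ext}
\Phi(A)=\sum_v\Phi(A_v)+\#\{\text{free $A$-orbits of unoriented edges}\},
\end{equation}
where vertex orbits and edge orbits are taken in that subtree. The value does not depend on the subtree. Indeed, when the subtree is enlarged, each new vertex has the same stabilizer as the edge joining it towards the old subtree.

\begin{prop}\label{prop:ext}
Formula \eqref{eq:ext} defines a weight on $G$.
\end{prop}
\begin{proof}
An abelian subgroup either fixes a vertex or is cyclic and acts freely on a line. So $\Phi$ has the required values on abelian subgroups.

Let $X$ be a $G$-set. Choose equivariantly a $G_x$-cocompact subtree $\cT_x$ for each $x\in X$, large enough to contain the finitely many vertices used below. The vertices and oriented edges of the graph $\bigsqcup_x\{x\}\times\cT_x$ form a configuration of index $\Phi(X)$.

To estimate $\kappa(x,x')$, choose a segment $D\subset\cT_x\cap\cT_{x'}$ and treat its vertices one at a time. At the vertex $v$, identify $(x,v)$ with $(x',v)$, and identify $(x,\eta)$ with $(x',\eta)$ for each oriented edge $\eta$ of $D$ ending at $v$. An interior vertex of $D$ does not increase the index, by Lemma \ref{lem:two}. If $D$ is not a point, an endpoint increases it by at most $\frac12$, by \eqref{eq:one}. The increase at any step is also at most the value of $\kappa$ on the two vertices being identified.

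When all vertices have been treated, we again have a $G$-graph over $\cT$, and its set of components is $X/(x\sim x')$. Suppose that two distinct oriented edges $\ep,\ep'$ have the same origin and the same image in $\cT$. Folding them equivariantly removes $2\delta(\ep,\ep')$ free orbits of oriented edges, so by \eqref{eq:one} it does not increase the index. Only finitely many successive folds are possible, because there are finitely many orbits of edges and their stabilizers lie in finitely generated abelian groups. At the end each component embeds in $\cT$, so the index is $\Phi(X/(x\sim x'))$. Therefore $\kappa(x,x')$ is at most the sum of the increases at the endpoints of $D$.

\smallskip
(W1). Take $D$ to be one vertex.

\smallskip
(W2). Let $c\ne1$ fix $x$ and $x'$. If $c$ fixes a vertex, take it as $D$. Otherwise let $D$ be a segment of the axis of $c$ that is longer than the translation length, and treat the endpoints last. Each endpoint is a $c^{\pm1}$-translate of an interior vertex, so its two copies are already identified.

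\smallskip
(W3). Let $a_1,a_2\in P$ be witnesses for $z_1,z_2$. We glue the trees of $y$ and $z_1$. By equivariance, identifying their vertices over $g^{-1}v$ is the same as identifying $(y,v)$ with $(z_2,v)$.

Suppose that $P$ fixes a vertex $v$. If $gv=v$, take $D=\{v\}$ and use (W3) in $G_v$. Otherwise take $D=[v,g^{-1}v]$ and start at $v$, where the increase is at most $\frac12$. From then on $a_1$ fixes $(y,v)$, and $a_1$ or $a_2$ fixes $(z_2,v)$. By (W2$'$), the other endpoint causes no increase.

Suppose instead that $P=\gen c$, where $c$ translates an axis $\ell:\Z\to\cT$ in the positive direction. We claim that $g$ does not fix the end $\ell(+\infty)$. If it did, then $u=c^{-1}gcg^{-1}$ and $cuc^{-1}$ would fix a common ray and hence commute. The CSA property would give $u\in P$ and then $g\in P$.

So, for some $t_0$, the line from $\ell(+\infty)$ to $g^{-1}\ell(+\infty)$ contains the disjoint rays $\ell[t_0,\infty)$ and $g^{-1}\ell[t_0,\infty)$. Let $a$ be a common power of $a_1$ and $a_2$ that translates $\ell$ by $\tau>0$. Take
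\[
D=[\ell(t_0+4\tau),\ g^{-1}\ell(t_0+2\tau)],
\]
and treat all its vertices except the second endpoint. The index has increased by at most $\frac12$. Write $w\sim_tw'$ if $(w,\ell(t))$ and $(w',\ell(t))$ are now identified. Then
\[
y\sim_tz_1\quad(t_0\le t\le t_0+4\tau),\qquad y\sim_tz_2\quad(t_0\le t<t_0+2\tau).
\]
Translate the first family by powers of $a_1$. Whether $a_1z_1=z_1$ or $a_1y=z_1$, we obtain $y\sim_tay$ for $t_0+\tau\le t\le t_0+3\tau$. Put $s=t_0+2\tau$. We have $z_2\sim_saz_2$: this is trivial if $a_2z_2=z_2$, and follows by translating by $a_2$ if $z_2=a_2y$. Translating $y\sim_{s-\tau}z_2$ by $a$ gives $ay\sim_saz_2$. Hence $y\sim_sz_2$, and the second endpoint causes no increase.
\end{proof}

\begin{proof}[Proof of Theorem C]
Put the weight of Lemma \ref{lem:base} on each leaf and apply Proposition \ref{prop:ext} repeatedly. We obtain a weight on $G$ with $\Phi(G)=b+k/2$. Adjoining $n$ generators one at a time to the trivial subgroup, we get $\Phi(G)\le n-1$ from (W1).
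\end{proof}

\section{The hierarchies of limit groups}\label{sec:hier}
For $A=\gen{a_1,\dots,a_r}\le\Gamma_p$, put
\[
\lambda(A)=\min_{\gamma\in\Gamma_p}\max_j|\gamma^{-1}a_j\gamma|\in{}^*\Z .
\]
A change of generators alters $\lambda(A)$ by a bounded factor. We call $A$ \textit{bounded} if $\lambda(A)$ is finite, or equivalently if $A$ is conjugate into $\Gamma$. A hierarchy is \textit{complete} if all its non-abelian leaves are bounded.

\begin{lem}\label{lem:split}
Let $A\le\Gamma_p$ be finitely generated, non-abelian and unbounded. Let $\cE$ be a finite family of finitely generated, non-abelian, bounded subgroups of $A$. Then one of the following holds.
\begin{itemize}
\item[(i)] $A=A_1*A_2$ with $A_1,A_2\ne1$, and each member of $\cE$ is conjugate into a factor.
\item[(ii)] $A$ is the fundamental group of a finite graph of finitely generated groups with nontrivial edge groups. Each edge joins an abelian vertex to a non-abelian one, and non-cyclic abelian subgroups are elliptic. Each non-abelian vertex group $A'$ is the fundamental group of a compact surface or satisfies $\lambda(A')\ll\lambda(A)$. Each member of $\cE$ is conjugate into a vertex group of the latter kind.
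\end{itemize}
\end{lem}
\begin{proof}
This is the usual application of the Rips machine. Conjugate $A$ so that its generators realize $\lambda(A)$, and rescale the Cayley graph of $\Gamma$ by $\lambda(A)$. We obtain a nontrivial minimal action of $A$ on an $\R$-tree. A finitely generated subgroup $A'$ fixing a point satisfies $\lambda(A')\ll\lambda(A)$, and each member of $\cE$ fixes a point. Stabilizers of arcs and of lines are abelian. Stabilizers of tripods and of unstable arcs are trivial \cite[Section 1]{SelaVII}.

By Guirardel's theorem \cite[Theorem 5.1]{Guirardel}, either $A$ splits freely relative to $\cE$, or the tree is a graph of actions of simplicial, surface and axial types. In the second case $A$ has a minimal splitting over abelian subgroups whose vertex groups are abelian, are surface groups, or fix a point. The members of $\cE$ are conjugate into vertex groups that fix a point. If some edge group is trivial, then (i) holds. If the splitting has no edge, then $A$ is a surface group and (ii) holds.

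Otherwise, pass to the tree of cylinders for the commutation relation on edge groups \cite{GL}. It is bipartite. The vertex groups of one colour are the previous non-abelian vertex groups, and those of the other colour are the maximal abelian subgroups containing an edge group. A non-cyclic abelian subgroup that was not elliptic acted on a line with nontrivial kernel, so it is now elliptic. The vertex groups are finitely generated by Corollary \ref{cor:abelian}(i). Thus (ii) holds.
\end{proof}

\begin{prop}\label{prop:hier}
Let $\cE$ be a finite family of finitely generated, non-abelian, bounded subgroups of $L_p$. Then $L_p$ has a complete hierarchy in which each member of $\cE$ is conjugate into a leaf.
\end{prop}
\begin{proof}
Begin with the hierarchy having one node. As long as there is a non-abelian unbounded leaf $A$, split it by Lemma \ref{lem:split}, relative to the conjugates of members of $\cE$ that have been placed in $A$. In case (ii), remove the edges one at a time. Then split each non-abelian surface vertex group that is not of the latter kind into a free product of cyclic groups. If the surface is closed, first cut it along a two-sided non-separating curve.

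The leaf $A$ contributed $1$ to $2b+k$. After the step its descendants contribute at least $2$, with one exception. The exception is case (ii) with a single non-abelian vertex group $A'$, satisfying $\lambda(A')\ll\lambda(A)$; there $2b+k$ is unchanged. By Theorem C, only finitely many steps are not exceptional.

Consider an exceptional step, and conjugate so that the generators of $A'$ have length at most $\lambda(A')$. The group $A$ is generated by $A'$, generators of the abelian vertex groups, and stable letters. For each of these additional generators $t$, there are $c,d\in A'\setminus\{1\}$ such that $tdt^{-1}$ commutes with $c$. By (H3), $t=c^N\gamma$ with $|\gamma|=O(\lambda(A'))$. Since $\lambda(A')\ll\lambda(A)$, one of them satisfies $\|c^N\|\gg\lambda(A')$, and then $c^N$ is long. By Lemma \ref{lem:long}, no nonzero power of this $t$ lies in the image of $A'$ in $\Gamma_p^{\rm ab}$.

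Hence the image of $A'$ in $\Gamma_p^{\rm ab}$ has smaller rank than that of $A$. A branch therefore contains at most $n$ exceptional steps, and the process stops.
\end{proof}

\begin{defi}
For $p\in\beta I$, let $b(p)$ be the least value of $b(\cH)$ over the complete hierarchies of $L_p$. By Theorem C, $0\le b(p)\le n-1$.
\end{defi}

\section{The cocycles associated with a hierarchy}\label{sec:cocycle}
Fix a hierarchy $\cH$ of $L=L_p$. We first attach to each node $A$ a finite family $\cR(A)$ relative to which it is hyperbolic.

For a leaf, put $\cR(A)=\{A\}$. For a free product, take the union of the families of the factors. Suppose that $C\ne1$. Enlarge the families of the factors by maximal cyclic subgroups if necessary, and choose representatives so that the two copies of $C$ lie in members $R_1$ and $R_2$. Define $R\le A$ as follows, where $t$ is the stable letter in the HNN case:
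\[
R=\begin{cases}
R_1*_CR_2&\text{if }A=A_1*_CA_2,\\
R_1*_CtR_2t^{-1}&\text{if }A=A_1*_C\text{ and }R_1\ne R_2,\\
\gen{R_1,t}=R_1*_C&\text{if }A=A_1*_C\text{ and }R_1=R_2.
\end{cases}
\]
Then $A$ is the fundamental group of a bipartite graph of groups. The factors $A_i$ are on one side, $R$ is on the other, and the edge groups are $R_1$ and $R_2$; in the last case there is only one edge. Let $\cR(A)$ consist of $R$ and the members of the families of the factors other than $R_1,R_2$. By the combination theorem \cite{Dahmani}, $A$ is hyperbolic relative to $\cR(A)$.

For a countable torsion-free group $Q$, let $\cN Q\subset\ell^2Q$ be the group von Neumann algebra and $\cU Q$ the algebra of affiliated operators. We use the following facts (see \cite[Chapter 8]{Luck} and \cite{PT}).
\begin{itemize}
\item Right $\cU Q$-modules have an additive dimension with $\dim\cU Q=1$. Nonzero right ideals have positive dimension.
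\item If $Q'\le Q$, then $\cU Q'\subset\cU Q$. If $g\ne1$, then $1-g$ is invertible in $\cU Q$.
\item Given finitely many $\xi\in\cU Q$, there are projections $e_j\nearrow1$ with $\xi e_j\in\cN Q$ for each of them. If $\xi\ne0$, then $\xi e_j\ne0$ for large $j$.
\end{itemize}

Let $\pi:L\to Q$ be a homomorphism that is nontrivial on every leaf and every nontrivial edge group of $\cH$. A cocycle $z:A\to\cU Q$ defines an affine action $g\cdot\xi=\pi(g)\xi+z(g)$. We say that $z$ is \textit{inner} on a subgroup if that subgroup has a fixed point. An element with $\pi(g)\ne1$ has exactly one fixed point. Hence $z$ is inner on every abelian subgroup with nontrivial image.

Let $Z(A;Q)$ be the right $\cU Q$-module of cocycles that are inner on all leaves below $A$. By uniqueness of fixed points and induction, these cocycles are inner on each member of $\cR(A)$.

\begin{lem}\label{lem:dim}
The restriction maps $Z(A;Q)\to Z(A_i;Q)$ are surjective, and $\dim Z(L;Q)=b(\cH)+1$.
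\end{lem}
\begin{proof}
For a leaf, $Z(A;Q)\cong\cU Q$. For a free product, $Z(A;Q)$ is the direct sum of the modules of the factors. For an amalgam over $C\ne1$, it consists of the pairs of cocycles that give $C$ the same fixed point. This is the kernel of a surjection $Z(A_1;Q)\oplus Z(A_2;Q)\to\cU Q$, and any cocycle on one factor is matched by an inner one on the other. For an HNN extension, the only condition on $z(t)$ is that $t$ carries the fixed point of one copy of $C$ to that of the other. So restriction is bijective. The formula follows by induction.
\end{proof}

\begin{prop}\label{prop:rigid}
There is a finite set $\Omega(\cH)\subset L\setminus\{1\}$, meeting every leaf and every nontrivial edge group, with the following property. Let $\pi:L\to Q$ be an epimorphism onto a torsion-free group that kills no element of $\Omega(\cH)$. If every cocycle in $Z(L;Q)$ vanishes on $\Ker\pi$, then $\pi$ is a filling of $(L,\cR(L))$.
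\end{prop}
\begin{proof}
Include in $\Omega(\cH)$ the sets given by Theorem \ref{theo:fill} for all nodes, with their enlarged families. Write $\bar A=\pi(A)$ and $Z(A)=Z(A;\bar A)\subset Z(A;Q)$. By Lemma \ref{lem:dim}, every cocycle in $Z(A)$ extends to $L$, and therefore descends to $\bar A$. We prove the following for every node $A$, starting from the leaves, where both are trivial.
\begin{itemize}
\item[(a)] The map $A\to\bar A$ is a filling of $(A,\cR(A))$.
\item[(b)] If $S\le\bar A$ is finitely generated and non-amenable, and every cocycle in $Z(A)$ is inner on $S$, then $S$ is conjugate into the image of a member of $\cR(A)$.
\end{itemize}

Let $\cT$ be the tree of the bipartite splitting above if $C\ne1$, and the tree of the free product if $C=1$. Put $N=A\cap\Ker\pi$ and $\bar\cT=N\backslash\cT$. This is a connected graph on which $\bar A$ acts. We assume first that $C\ne1$.

\smallskip
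\textit{Step 1: separating two edges.}
Let $v_i$ be the vertex of $\bar\cT$ corresponding to $\bar A_i$. The edges at $v_i$ are the cosets in $\bar A_i$ of the relevant groups $\bar R_j$. A cocycle $z\in Z(A_i)$ assigns to each such edge $\ep$ the fixed point $\xi_\ep$ of its stabilizer.

By (a) for $A_i$ and Theorem \ref{theo:fill}, the groups $\bar R_j$ belong to a peripheral family of the relatively hyperbolic group $\bar A_i$. So the stabilizers of two distinct edges $\ep,\ep'$ at $v_i$ generate a non-amenable group that is not parabolic. By (b) for $A_i$, some $z$ has $\xi_\ep\ne\xi_{\ep'}$. After multiplying on the right by a projection, we may also assume that all values of $z$ and all the points $\xi$ lie in $\cN\bar A_i$.

\smallskip
\textit{Step 2: a cocycle on $A$.}
For such a $z$, define a function on the ordered pairs of edges at the vertices $gv_i$, $g\in\bar A$, by
\[
\theta(g\ep,g\ep')=g(\xi_{\ep'}-\xi_\ep)\in\ell^2(g\bar A_i).
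\]
This is well defined because $\xi_{a\ep'}-\xi_{a\ep}=a(\xi_{\ep'}-\xi_\ep)$ for $a\in\bar A_i$. Put $\theta=0$ at all other vertices. For a path between vertices of type $R$, let $\theta$ be the sum over its turns. This sum is unchanged by removing backtracks.

Let $o\in\cT$ be the vertex corresponding to $R$. For $g\in A$, let $\tilde z(g)$ be the value of $\theta$ on the image of $[o,go]$. Then $\tilde z$ is a cocycle. On $A_i$ it differs from $z$ by an inner cocycle, and it vanishes on the other factor if there is one. So $\tilde z\in Z(A)$. The turns of an embedded path or cycle occur at distinct vertices, so they contribute mutually orthogonal vectors.

\smallskip
\textit{Step 3: proof of \textup{(a)}.}
Suppose that $\bar\cT$ contains an embedded cycle. After a translation, it lifts to a path from $o$ to $go$ with $g\in N$. By Step 1, we can choose $z$ so that one turn of the cycle has a nonzero value. Orthogonality gives $\tilde z(g)\ne0$, although $\tilde z$ descends to $\bar A$. So $\bar\cT$ is a tree. Consequently $N$ is generated by its intersections with the vertex stabilizers of $\cT$, and (a) follows from (a) for the factors.

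\smallskip
\textit{Step 4: proof of \textup{(b)}.}
Each $\tilde z$ is bounded on $S$ in the $\ell^2$-norm. Indeed, write $\tilde z(s)=(1-s)\xi$ for $s\in S$, and choose projections $e_j\nearrow1$ with $\xi e_j\in\cN\bar A$. Then $\|(1-s)\xi e_j\|_2\le\|\tilde z(s)\|_2$. Since $S$ is non-amenable, these inequalities for the generators of $S$ bound $\|\xi e_j\|_2$ independently of $j$. Hence $\|\tilde z(s)\|_2=\lim_j\|(1-s)\xi e_j\|_2$ is bounded.

If some $s\in S$ were hyperbolic on $\bar\cT$, we could choose $z$ giving a nonzero value to a turn of its axis. Orthogonality would then give $\|\tilde z(s^m)\|_2\to\infty$. So every element of $S$ is elliptic, and $S$ fixes a vertex. If it has type $R$, we are done.

Otherwise we may assume that $S\le\bar A_i$. Every $z\in Z(A_i)$ extends to an element of $Z(A)$, so $S$ has a fixed point in $\cU\bar A$. This point equals $(1-s)^{-1}z(s)$ for any $s\in S\setminus\{1\}$, so it lies in $\cU\bar A_i$. Now (b) for $A_i$ applies.

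\smallskip
If $C=1$, the edges of $\bar\cT$ form one free $\bar A$-orbit. Take any vertex $o$, and let $\tilde z(g)\in\Z\bar A$ be the $1$-chain carried by the image of $[o,go]$. This cocycle is inner on both factors. It is nonzero on embedded cycles and unbounded on the powers of a hyperbolic element. Steps 3 and 4 apply with this $\tilde z$.
\end{proof}

\section{The space of marked subgroups}\label{sec:space}
It remains to control the quotients of the members of $\cR(L)$. We place them in iterated extensions of centralizers (compare \cite{BMR}).

\begin{defi}
A \textit{tower} is a finitely generated group $T$ with $\Gamma\le T\le\Gamma_p$ which is hyperbolic relative to a finite family $\cP$ of nontrivial abelian subgroups, and for which $r_h:T\to\Gamma$ is a filling for almost every $h$.
\end{defi}

The group $\Gamma$ is a tower, with $\cP=\emptyset$.

\begin{lem}\label{lem:tower}
Let $T$ be a tower, $c,d\in T\setminus\{1\}$ and $y\in\Gamma_p$. Suppose that $ycy^{-1}$ commutes with $d$. Then the centralizers of $c$ and $d$ in $T$ are conjugate in $T$, and $\gen{T,y}$ is a tower.
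\end{lem}
\begin{proof}
After enlarging $\cP$ and changing representatives, we may assume that the centralizer $P$ of $c$ belongs to $\cP$, and that the centralizer of $d$ is conjugate to a member of $\cP$. By Theorem \ref{theo:fill}, for almost every $h$ the images of the members of $\cP$ form a malnormal family of nontrivial subgroups of $\Gamma$. So they are pairwise non-conjugate maximal cyclic subgroups. This proves the first assertion.

We may now multiply $y$ by an element of $T$ so that $ycy^{-1}$ commutes with $c$. By the CSA property, $P_1=\gen{P,y}$ is then abelian. The abstract amalgam $T_1=T*_PP_1$ is hyperbolic relative to $(\cP\setminus\{P\})\cup\{P_1\}$ \cite{Dahmani}, and it maps onto $\gen{T,y}$.

For almost every $h$ we have $r_h(P_1)=r_h(P)$, because $r_h(P)$ is maximal cyclic. So the quotient of $T_1$ by the kernels of $r_h$ on its peripheral subgroups equals the corresponding quotient of $T$, which is $\Gamma$. That is, the induced map $T_1\to\Gamma$ is a filling. The peripheral subgroups of $T_1$ embed in $\Gamma_p$, so any given nontrivial element of them survives for almost every $h$. By Theorem \ref{theo:fill}, the same holds for any given nontrivial element of $T_1$. Hence $T_1=\gen{T,y}$.
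\end{proof}

\begin{prop}\label{prop:local}
Every $p\in\beta I$ has an open neighbourhood $\cO$, with a function $d:\cO\to\{0,\dots,4n-2\}$, such that:
\begin{itemize}
\item[(i)] $b(q)\le b(p)$ for all $q\in\cO$.
\item[(ii)] If $q\in\cO$ and $q'$ is sufficiently close to $q$, then $d(q')\le d(q)$. If in addition $d(q')=d(q)$ and $b(q')=b(q)=b(p)$, then $L_{q'}=L_q$ in $\cG_n$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\cH$ be a complete hierarchy of $L=L_p$ with $b(\cH)=b(p)$. Write its non-abelian leaves as $H_j\le y_j\Gamma y_j^{-1}$ for $1\le j\le k$. By Theorem C, $k\le2n-2$. Put $L'=\gen{\Gamma,L,y_1,\dots,y_k}$.

\smallskip
\textit{Step 1: the parameters.}
We claim that there is a tower $T\le L'$ such that every non-abelian member of $\cR(L)$ is conjugate into $T$ by an element of $L'$. Follow the construction of the families $\cR(A)$, starting with the tower $\Gamma$, which suffices for the leaves.

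Suppose that a newly formed group $R$ is non-abelian. By the CSA property, one of its factors is non-abelian. After conjugation in $L'$, this factor lies in the current tower, and hence so does $C$. If the other factor is abelian, its generators commute with $C$, and we adjoin them by Lemma \ref{lem:tower}. If the other factor is non-abelian, some $y\in L'$ conjugates it into the tower. Then $y$ conjugates $C$ into the tower, and we adjoin $y$. If $R$ is an HNN extension, we adjoin its stable letter in the same way. This proves the claim.

Next, sort the abelian members of $\cR(L)$ by the conjugacy classes of their centralizers in $\Gamma_p$. Conjugate the members of each class into one centralizer, and take the abelian group that they generate. Let $\cA$ be the list consisting of these groups and the peripheral subgroups of $T$. The latter have pairwise non-conjugate centralizers in $\Gamma_p$, by Lemma \ref{lem:tower}. Applying Corollary \ref{cor:abelian}(ii) to the two parts of $\cA$ separately, we get
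\begin{equation}\label{eq:par}
\sum_{P\in\cA}(\rank P-1)\le n+(n+k)\le4n-2.
\end{equation}

\smallskip
\textit{Step 2: the neighbourhood.}
Let $L''$ be generated by $L'$ and the finitely many conjugating elements just used. Let $\Omega(T)$ be a set given by Theorem \ref{theo:fill} for $T$. Choose $U\in p$ such that, for every $h\in U$:
\begin{itemize}
\item $r_h:L''\to\Gamma$ is a homomorphism that is the identity on $\Gamma$ and induces $h$ on $F_n$;
\item $r_h$ restricts to a filling of $T$;
\item $r_h$ kills no element of $\Omega(\cH)\cup\Omega(T)$ and is nontrivial on every member of $\cA$.
\end{itemize}
Put $\cO=\{q\mid U\in q\}$. For $q\in\cO$, the maps $r_h$ define a homomorphism $\pi_q:L''\to\Gamma_q$, which restricts to the marked epimorphism $L\to L_q$. Put
\[
K_P(q)=P\cap\Ker\pi_q,\qquad d(q)=\sum_{P\in\cA}\bigl(\rank\pi_q(P)-1\bigr).
\]
By \eqref{eq:par}, $0\le d(q)\le4n-2$.

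\smallskip
\textit{Step 3: proof of \textup{(i)}.}
The groups $\pi_q(H_j)$ are non-abelian and bounded. By Proposition \ref{prop:hier}, $L_q$ has a complete hierarchy $\cH'$ in which they are conjugate into leaves. The cocycles $L_q\to\cU L_q$ that are inner on the leaves of $\cH'$ therefore pull back to a submodule $Z'\subset Z(L;L_q)$. Lemma \ref{lem:dim} gives
\[
b(q)\le b(\cH')=\dim Z'-1\le\dim Z(L;L_q)-1=b(p).
\]

\smallskip
\textit{Step 4: proof of \textup{(ii)}.}
Suppose that $b(q)=b(p)$. Then $Z(L;L_q)/Z'$ has dimension zero. For $g\in L\cap\Ker\pi_q$, evaluation at $g$ vanishes on $Z'$. Its image is thus a right ideal of dimension zero, hence is zero. By Proposition \ref{prop:rigid}, the map $L\to L_q$ is a filling. So $L_q$ is determined by the kernels of $\pi_q$ on the members of $\cR(L)$.

These kernels are in turn determined by the groups $K_P(q)$ for $P\in\cA$. This is clear for the abelian members. For the others, let $T_q$ be the quotient of $T$ by the normal closure of the groups $K_P(q)$ with $P$ peripheral in $T$. It suffices to show that $T_q\to\Gamma_q$ is injective. By Theorem \ref{theo:fill}, $T_q$ is hyperbolic relative to the groups $P/K_P(q)$. Since the $K_P(q)$ are finitely generated, $r_h$ induces a filling $T_q\to\Gamma$ for $q$-almost every $h$. Any given nontrivial element of $P/K_P(q)$ survives for $q$-almost every $h$. Theorem \ref{theo:fill}, applied to $T_q$, now gives the injectivity.

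Finally, let $q\in\cO$ be arbitrary. By finite generation, $K_P(q)\subset K_P(q')$ for all $P\in\cA$ when $q'$ is close to $q$. So $d(q')\le d(q)$. The groups $\pi_q(P)$ are free abelian, so equality forces $K_P(q)=K_P(q')$ for all $P$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem B]
For a closed set $Y\subset\beta I$, let $\partial Y$ be the closed set of points of $Y$ at which the restriction of $q\mapsto L_q$ to $Y$ is not locally constant. By compactness, every non-isolated point of the image of $Y$ is the image of a point of $\partial Y$. So it suffices to prove that $\partial^{\,n(4n-1)}\beta I=\emptyset$.

Suppose that $b\ge j$ on $Y$, and let $p\in Y$ satisfy $b(p)=j$. Take $\cO$ and $d$ from Proposition \ref{prop:local}. Then $b=j$ on $Y\cap\cO$. We claim that $d\ge i$ on $\partial^iY\cap\cO$. If this holds for $i$, and $q\in\partial^iY\cap\cO$ has $d(q)=i$, then $d$ is constant near $q$ in $\partial^iY$. By Proposition \ref{prop:local}(ii), so is the marked group, and hence $q\notin\partial^{i+1}Y$. The claim follows by induction.

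In particular $p\notin\partial^{4n-1}Y$. Thus $b\ge j+1$ on $\partial^{4n-1}Y$. Since $0\le b\le n-1$, repeating this $n$ times completes the proof.
\end{proof}

\section{An application to the growth rates}\label{sec:growth}
In this section, $\Gamma$ is any non-elementary, virtually torsion-free hyperbolic group.

\begin{cor}\label{cor:virt}
If $\Gamma_0$ is a torsion-free normal subgroup of index $m$ in $\Gamma$, then $\cL_n(\Gamma)^{(4m^2n^2)}=\emptyset$.
\end{cor}
\begin{proof}
There are finitely many homomorphisms $\psi:F_n\to\Gamma/\Gamma_0$. Each $\Ker\psi$ is free of some rank $n'\le mn$. If $h:F_n\to\Gamma$ lifts $\psi$, then $\Ker h$ equals the kernel of the restriction $\Ker\psi\to\Gamma_0$. So $\cL_n(\Gamma)$ is a finite union of closed sets, each of which embeds in some $\cL_{n'}(\Gamma_0)$. Taking derived sets commutes with finite unions, and Theorem B applies.
\end{proof}

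Let $M_n\subset\cG_n$ be the set of $n$-markings of $\Gamma$ itself. We use the following known results, which hold for all non-elementary hyperbolic groups.

\begin{theo}\label{theo:known}
\textup{(i)} \textup{(Fujiwara--Sela \cite[Section 2]{FS})} The set $\xi(\Gamma)$ is well-ordered. If $(\Gamma,S_i)\in M_n$ converges to $(L,S)$, then $e(\Gamma,S_i)$ converges to $e(L,S)$.

\textup{(ii)} \textup{(Arzhantseva--Lysenok \cite{AL})} There is $\alpha>0$ such that $e(\Gamma,S)\ge\alpha\cdot\#S$ for every finite generating set $S$.
\end{theo}

\begin{proof}[Proof of Theorem A]
Recall that a bounded well-ordered subset of $\R$ has order type at least $\omega^j$ if and only if the $j$-th derived set of its closure is nonempty. By Theorem \ref{theo:known}(i) and a diagonal argument, $e$ is continuous on the compact set $\overline{M_n}\subset\cL_n(\Gamma)$. Therefore
\[
e(\overline{M_n})^{(j)}\subset e\bigl(\overline{M_n}^{\,(j)}\bigr)\qquad\text{for all }j.
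\]
By Corollary \ref{cor:virt}, $e(M_n)$ has order type less than $\omega^{4m^2n^2}$. By Theorem \ref{theo:known}(ii), every proper initial segment of $\xi(\Gamma)$ is contained in some $e(M_n)$. So the order type of $\xi(\Gamma)$ is at most $\omega^\omega$.

The opposite inequality follows the method of \cite[Section 4]{FS}; we include the argument. Choose $c\in\Gamma$ of infinite order that is central in the maximal virtually cyclic subgroup $E$ containing it \cite{Olshanskii}. The group $G_j=\Gamma*_E(E\times\Z^j)$ is hyperbolic relative to $E\times\Z^j$. Sending the last generator of $\Z^j$ to $c^N$ defines a filling $G_j\to G_{j-1}$ with infinite kernel. By Theorem \ref{theo:fill}, each marking of $G_j$ is the limit of its images as $N\to\infty$. In particular it belongs to some $\overline{M_n}$.

These images have strictly smaller growth rates, because non-elementary relatively hyperbolic groups are growth tight \cite{Yang}. By continuity and induction on $j$, every growth rate of $G_j$ lies in the $j$-th derived set of $\overline{\xi(\Gamma)}$. So the order type is at least $\omega^j$ for every $j$.
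\end{proof}

Coxeter groups of finite rank are virtually torsion-free by Selberg's lemma, and fundamental groups of closed negatively curved manifolds are torsion-free. Theorem A therefore gives the following.

\begin{cor}
Let $\Gamma$ be the reflection group of a compact Coxeter polyhedron in $\mathbb H^d$, or the fundamental group of a closed negatively curved $d$-manifold, where $d\ge2$. Then the growth rates of $\Gamma$ form a well-ordered set of type $\omega^\omega$.
\end{cor}

\end{document}
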